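# A Wulff theorem for the vacant set of random walk and random interlacements

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $d\ge3$ and let $u$ be any non-critical level. We determine the exact stretched-exponential rate for the volume of a finite vacant cluster of random interlacements, and show that a large finite cluster is asymptotically a Euclidean ball. We deduce the size, with its constant, of the largest non-giant component left vacant by random walk on the torus. We also prove that the capacity of a finite cluster has an exponential tail, as conjectured by Goodman and den Hollander for large $u$, and find the exact rate in $d=3$. It follows that the percolation function is analytic throughout the supercritical phase.

## 1. Introduction

Let $\mathcal V^u\subset\mathbb Z^d$ be the vacant set of random interlacements at level $u>0$ [S1]. Its law is characterised by $\mathbb P^u(K\subset\mathcal V^u)=e^{-u\operatorname{cap}K}$. Let $\mathcal C$ be the vacant cluster of the origin, let $\theta(u)=\mathbb P^u(|\mathcal C|=\infty)$, and let $u_*\in(0,\infty)$ be the critical level. The set $\mathcal V^u$ is the local limit of the set left unvisited by random walk on $(\mathbb Z/N\mathbb Z)^d$ at time $uN^d$.

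### Previous results

Goodman and den Hollander [GH] determined the largest components of the complement of a Wiener sausage on the torus. Their hypothesis on the radius corresponds to a diverging level, $u\gg(\log N)^{2/d}$, where the largest component is an empty ball. They asked what happens at bounded levels. They also conjectured that $\operatorname{cap}\mathcal C$ has an exponential tail for large $u$ [GH, §1.6.3].

At bounded levels, the best results I know are the following.

* Following perturbative work [BS, TW], Duminil-Copin, Goswami, Rodriguez, Severo and Teixeira [D+] proved that the transition at $u_*$ is sharp. On the torus, for $u>u_*$, all components have size at most $(\log N)^\lambda$ for an unspecified $\lambda$. For $u<u_*$ they obtain a giant component, and uniqueness after sprinkling.
* Goswami, Rodriguez and Shulzhenko [GRS1, GRS2] proved local uniqueness for all $u<u_*$ and determined the decay of the truncated two-point function. Together with [S5], this shows that $\theta$ is $C^1$ on $[0,u_*)$.
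* Sznitman [S4] found the cost and shape of a macroscopic hole in the supercritical cluster. The structure inside the hole was left open.
* For level sets of the Gaussian free field, Panagiotis and Severo [PS] proved an exponential capacity tail, analyticity, and a volume bound $\exp(-cn^{(d-2)/d})$. The sharp constants and the case of interlacements were left open.

### New results

Put
$$s_*=\sqrt{u_*},\qquad a=|\sqrt u-s_*|,\qquad \vartheta(h)=\theta\big((s_*-h)_+^2\big),\qquad I(F)=\frac1{2d}\int|\nabla F|^2,$$
with $\theta(0)=1$. Let $\mathbb B_\rho$ be the Euclidean ball of radius $\rho$, let $\omega_d=|\mathbb B_1|$, and let $\kappa=(d-2)\omega_d/2$. Then $\kappa\rho^{d-2}$ is the minimum of $I(F)$ over functions $F$ that equal $1$ on $\mathbb B_\rho$ and vanish at infinity. Define
$$\Lambda(a)=\inf\Big\{a^2\kappa\rho^{d-2}+I(\psi):\ \rho>0,\ 0\le\psi\in H^1_0(\mathbb B_\rho),\ \int_{\mathbb B_\rho}\vartheta(\psi)\ge1\Big\}.\tag{1.1}$$
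The constraint forces $\omega_d\rho^d\ge1$, so $0<\Lambda(a)<\infty$ for $a>0$.

For a finite set $C\subset\mathbb Z^d$, let $D_L(C)$ be the union of the cubes $x+[0,L]^d$, $x\in L\mathbb Z^d$, for which $x+[0,L)^d$ meets $C$. Let $\operatorname{Asym}_L(C)$ be the minimum of $|D_L(C)\triangle B|/|B|$ over Euclidean balls $B$ of volume $|D_L(C)|$.

**Theorem 1 (volume and shape).** For every $d\ge3$ and $u\ne u_*$,
$$\lim_{n\to\infty}n^{-(d-2)/d}\log\mathbb P^u(n\le|\mathcal C|<\infty)=-\Lambda(a).$$
There is $A=A(d)$ such that, whenever $(\log n)^A\le L_n=n^{o(1)}$ and $\alpha>0$,
$$\limsup_{n\to\infty}n^{-(d-2)/d}\log\mathbb P^u\big(n\le|\mathcal C|<\infty,\ \operatorname{Asym}_{L_n}(\mathcal C)>\alpha\big)<-\Lambda(a).$$

**Theorem 2 (torus).** Run the rate-one continuous-time simple random walk on $(\mathbb Z/N\mathbb Z)^d$ for time $uN^d$. Let $M_N$ be the volume of the largest vacant component if $u>u_*$, and of the second largest if $u<u_*$. Then
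$$\frac{M_N}{(\log N)^{d/(d-2)}}\longrightarrow\Big(\frac d{\Lambda(a)}\Big)^{d/(d-2)}\quad\text{in probability}.$$
When this component is lifted to $\mathbb Z^d$ with any of its sites at the origin, its asymmetry at scale $L=\lceil(\log\log N)^{A+1}\rceil$ tends to $0$ in probability. If $u<u_*$, the density of the largest component tends to $\theta(u)$ in probability.

**Theorem 3 (capacity).** For every $a_0>0$ there are $c,C>0$ such that
$$\mathbb P^u(n\le\operatorname{cap}\mathcal C<\infty)\le Ce^{-cn}\qquad\text{for all $n$ and all $u$ with }a\ge a_0 .$$
For fixed $u\neq u_*$ this probability is at least $e^{-(a^2+o(1))n}$. In $d=3$,
$$\lim_{n\to\infty}\frac1n\log\mathbb P^u(n\le\operatorname{cap}\mathcal C<\infty)=-(\sqrt u-\sqrt{u_*})^2 .$$

**Theorem 4 (analyticity).** The function $\theta$ is real-analytic on $(0,u_*)$. For each $j\ge1$, the function $\mathbb E^u[|\mathcal C|^j;|\mathcal C|<\infty]$ is real-analytic on $(0,\infty)\setminus\{u_*\}$.

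The constant in Theorems 1 and 2 depends on $u$ only through $a$. Hence levels with $\sqrt u+\sqrt{u'}=2\sqrt{u_*}$ are dual: to first order, the second largest component at the supercritical level has the size of the largest component at the subcritical level.

As $u\to\infty$, (1.1) gives $\Lambda(a)\sim u\kappa\omega_d^{-(d-2)/d}$, the cost of the empty ball found in [GH]. We do not treat $u=u_*$, the exact capacity rate for $d\ge4$, or the Brownian model.

### Method

We follow Sznitman's principle [S3] of separating a slowly varying local level from local fluctuations, but implement it differently.

1. Section 3 shows that the configuration in a box is typical for its own empirical level, whatever happens far away.
2. Section 4 controls the whole profile of levels at once by Gaussian isoperimetry. No counting of coarse-grained shapes is needed.
3. Section 5 shows that the equilibrium measure of a connected set cannot concentrate on a sparse random set. This gives the capacity bound.
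4. Section 7 uses a Pólya–Szegő inequality for functions with small cracks. This gives the volume bound in both phases at once.

## 2. Notation and quoted results

Lattice distances and diameters are in the sup-norm, and $B(x,r)$ is the sup-norm ball. Walks jump at rate one. We write $g$ for the Green function, $e_K$ for the equilibrium measure of $K$, and
$$\mathcal E(f)=\frac1{2d}\sum_{\{y,y'\}\text{ edge}}(f(y)-f(y'))^2 .$$
Let $\mathcal H$ be the completion of the finitely supported functions under $\mathcal E$. Its elements vanish at infinity and satisfy
$$\langle e_K,|f|\rangle^2\le\operatorname{cap}(K)\,\mathcal E(f).\tag{2.1}$$
Let $\ell$ be the occupation-time field of the interlacement, so that $\mathbb E^u\ell_y=u$ and $\mathcal V=\{\ell=0\}$.

For even $r$, let $G_r(x)$ be the event that both of the following hold:

* $\mathcal V\cap B(x,r/2)$ contains a connected set of diameter at least $r/10$;
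* all connected subsets of $\mathcal V\cap B(x,r)$ of diameter at least $r/10$ are connected to each other in $\mathcal V\cap B(x,2r)$.

We use three results on interlacements. In the first two, $c=c(d)>0$.

**(Q1)** [D+, Theorem 1.2(i)] If $v_0>u_*$, then $\mathbb P^v(0\text{ is joined in }\mathcal V\text{ to distance }r)\le C(v_0)e^{-r^c}$ for all $v\ge v_0$.

**(Q2)** [D+, Theorem 1.2(ii)] and [GRS1, Theorem 1.1] If $v_0<u_*$, then $\mathbb P^v(G_r(x)^c)\le C(v_0)e^{-r^c}$ for all $v\le v_0$.

**(Q3)** [S2] If $\eta$ is a centred Gaussian field with covariance $g/2$, independent of $\ell$, then $\ell+\eta^2$ has the law of $(\sqrt u+\eta)^2$.

Comparing $G_r$ at neighbouring sites gives a gluing property.

**(G)** Suppose $S$ is connected and $G_r(x)$ holds for all $x\in S$. Then one cluster of $\mathcal V\cap\bigcup_{x\in S}B(x,2r)$ meets every $B(x,r/2)$, $x\in S$, and contains every site of $S$ that is joined to distance $r$.

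The function $\theta$ is a decreasing limit of continuous non-increasing functions, so it is left-continuous. Thus $\vartheta$ is non-decreasing and upper semicontinuous. It is continuous on $(0,\infty)$ because $\theta$ is continuous on $[0,u_*)$. We do not need continuity of $\theta$ at $u_*$.

## 3. Local equilibrium

Fix $\varepsilon\in(0,1/4)$. For a large integer $L$ put
$$r=2\lceil L^{1/(4d+4)}\rceil,\qquad R=L^{2d}.$$
For $x\in L\mathbb Z^d$ define the *cell* $Q_x=x+[0,L)^d$ and the *window* $W_x=B(x,3L)$. Let $\lambda_x$ be the average of $\ell$ over $W_x$, and put $h_x=s_*-\sqrt{\lambda_x}$.

A site is *large* if it is joined in $\mathcal V$ to distance $r$. Let $\operatorname{dens}_x$ be the fraction of large sites in $Q_x$. The cell is *regular* if the following hold.

* **(R1)** $\vartheta(h_x-\varepsilon)-\varepsilon\le\operatorname{dens}_x\le\vartheta(h_x+\varepsilon)+\varepsilon$.
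* **(R2)** If $h_x\le-\varepsilon$, then $Q_x$ has no large site.
* **(R3)** If $h_x\ge\varepsilon$, then each cell $Q_{x'}$ with $|x'-x|\le L$ has a large site, and all large sites of these cells lie in one cluster of $\mathcal V\cap W_x$.

Regularity depends only on $\ell|_{W_x}$, and its definition does not involve $u$.

**Lemma 3.1.** There are $\gamma=\gamma(d)\in(0,1/2)$ and $L_0(\varepsilon)$ such that, for all $L\ge L_0(\varepsilon)$ and all $u>0$,
$$\mathbb P^u\big(Q_x\text{ is irregular}\ \big|\ \ell_y,\ y\notin B(x,R)\big)\le p_L:=e^{-L^\gamma}.$$

*Proof.* Write $W=W_x$ and $U=B(x,R)$.

*Step 1: an unconditional estimate.* Let $0\le v\le(s_*+2)^2$, and let $\theta_r(v)=\mathbb P^v(0\text{ is large})$. We claim that, outside an event of $\mathbb P^v$-probability $C(\varepsilon)e^{-L^{c}}$,
$$|\sqrt{\lambda_x}-\sqrt v|\le\varepsilon/2,\qquad|\operatorname{dens}_x-\theta_r(v)|\le\varepsilon/2 .\tag{3.1}$$

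Split the interlacement into $L^{d-2}$ independent layers of level $vL^{2-d}$. In each layer, the number of trajectories meeting $W$ is Poisson with bounded mean. The time that one trajectory spends in $W$, and its number of visits to $W$, have exponential tails on the scale $L^2$.

Put $\beta=1/(4d+4)$, and delete each layer for which either total exceeds $L^{2+\beta}$. With probability at least $1-CL^{d-2}e^{-cL^\beta}$ nothing is deleted. The means of $\lambda_x$ and $\operatorname{dens}_x$ therefore change by $o(1)$.

After this truncation, resampling one layer changes $\lambda_x$ and $\operatorname{dens}_x$ by at most $Cr^dL^{2+\beta-d}\le CL^{9/4-d}$. The squares of these bounds sum to at most $CL^{5/2-d}\le CL^{-1/2}$. The bounded differences inequality gives (3.1).

By monotonicity, and convergence $\theta_r\to\theta$ on a finite grid of levels, for large $L$ we have
$$\theta(v)\le\theta_r(v)\le\theta\big((\sqrt v-\varepsilon/2)_+^2\big)+\varepsilon/2$$
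uniformly in $v$. So (3.1) implies (R1).

Under (3.1), condition (R2) is vacuous unless $\sqrt v\ge s_*+\varepsilon/2$, and in that case we apply (Q1). Condition (R3) is vacuous unless $\sqrt v\le s_*-\varepsilon/2$, and in that case we apply (Q2) and (G). Thus, uniformly in $v$,
$$\mathbb P^v\big(Q_x\text{ is irregular or (3.1) fails}\big)\le C(\varepsilon)e^{-L^c}.\tag{3.2}$$

*Step 2: the conditional law.* The *core* of a path meeting $W$ is its part from the first to the last visit to $W$. Under $\mathbb P^v$ there are Poisson$(v\operatorname{cap}W)$ cores. They are independent, with law
$$\pi(\omega)=e_W(y)\,w(\omega)\,e_W(y')/\operatorname{cap}W .$$
Here $y,y'$ are the endpoints of $\omega$ and $w$ is the random walk weight. Holding times are independent exponentials throughout.

Condition on the trajectories with their sojourns in $U$ erased, and on which sojourns meet $W$. This determines $\ell$ outside $U$. By the Markov property, the sojourns are conditionally independent bridges. For a sojourn that meets $W$ and has outer endpoints $z,z'$, reversibility shows that its core has law proportional to
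$$J(y,z)\,w(\omega)\,J(y',z')\,\mathbf 1\{\omega\subset U\},$$
where $J(y,z)=P_y(\text{exit }U\text{ at }z\text{ before returning to }W)$.

Let $H(y,z)=P_y(\text{exit }U\text{ at }z)$. By the Harnack inequality and the gradient estimate, $H(\cdot,z)=(1+O(L^{-d}))H(x,z)$ on $B(x,L^d+1)$. From outside $B(x,L^d)$, the walk hits $W$ with probability $O(L^{1-d})$. Stopping at the exit from $B(x,L^d)$ gives
$$J(y,z)=(1+O(L^{1-d}))\,e_W(y)H(x,z).$$
Also $\pi(\omega\subset U)=1-O(L^{1-d})$. Hence each core has conditional law at most $(1+CL^{1-d})\pi$.

Let $k$ be the number of these cores and let $k_0=\lceil(s_*+1)^2\operatorname{cap}W\rceil=O(L^{d-2})$.

If $k\le k_0$, their joint law is at most $2\pi^{\otimes k}$. Take $v=k/\operatorname{cap}W$. Under $\mathbb P^v$ there are exactly $k$ cores with probability at least $c(k+1)^{-1/2}$. So (3.2) gives the required bound.

If $k>k_0$, apply the same argument to the first $k_0$ cores. Outside an event of the same small probability, they alone give $h_x\le-1/2$ and no large site in $Q_x$. Both properties survive the addition of more cores, and together they imply regularity. ∎

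Divide the cells into at most $R^d$ *classes*, according to $x$ modulo $2R$. By Lemma 3.1 and successive conditioning:

**(3.3)** *Within each class, the set of irregular cells is stochastically dominated by independent Bernoulli$(p_L)$ marks.*

A *boundary cell* of a cluster is a cell that meets the cluster and has a face-neighbour that does not. If the cluster has diameter at least $2r$, all its sites are large. Then (R2) and (R3) give:

**(3.4)** *Every regular boundary cell has $|\sqrt{\lambda_x}-s_*|<\varepsilon$.*

So in both phases the local level is critical on the boundary of a cluster.

## 4. The energy of the level profile

**Lemma 4.1.** Let $\mathcal A$ be a Borel set of fields with $P(\eta\in\mathcal A)\ge1/2$. Let $E$ be an event for $\ell$ with $\mathbb P^u(E)>2e^{-t}$. Then there exist $\ell\in E$, $\zeta,\zeta'\in\mathcal A$ and $f\in\mathcal H$ such that
$$\mathcal E(f)\le t,\qquad\ell+\zeta^2=(\sqrt u+f+\zeta')^2 .\tag{4.1}$$

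*Proof.* The squared Cameron–Martin norm of $\eta$ is $2\mathcal E$. By the Gaussian isoperimetric inequality [B], $\eta$ belongs to $\mathcal A+\{f\in\mathcal H:\mathcal E(f)\le t\}$ with probability at least $P(\mathcal N(0,1)\le\sqrt{2t})\ge1-e^{-t}$.

Under the common law in (Q3), the possible right sides in (4.1) therefore form a set of measure at least $1-e^{-t}$. The possible left sides form a set of measure greater than $e^{-t}$. Both sets are analytic, hence measurable, so they intersect. ∎

Write $\langle\cdot\rangle_x$ for the average over $W_x$, and put
$$\operatorname{dev}_x(\zeta)=|\langle\zeta\rangle_x|+\big|\langle\zeta^2\rangle_x^{1/2}-(g(0,0)/2)^{1/2}\big| .$$
Call a cell *noisy* for $\zeta$ if $\operatorname{dev}_x(\zeta)>\delta$. Call it *rough* for $f$ if the oscillation of $f$ on $W_x$ exceeds $\delta$.

Suppose (4.1) holds, and $Q_x$ is neither rough for $f$ nor noisy for $\zeta$ or $\zeta'$. Take $y\in W_x$ and $b=\sqrt u+f(y)$. Averaging (4.1) gives $|\lambda_x-b^2|\le C\delta(1+|b|)$, hence $|\sqrt{\lambda_x}-|b||\le C\sqrt\delta$. We fix $\delta=\delta(\varepsilon)$ so that, for such cells,
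$$\big|\sqrt{\lambda_x}-|\sqrt u+f(y)|\big|\le\varepsilon\qquad(y\in W_x).\tag{4.2}$$

By Cauchy–Schwarz along a path, a rough window carries energy at least $c\delta^2/L$. Windows have bounded overlap, so
$$\#\{\text{rough cells}\}\le CL\delta^{-2}\mathcal E(f).\tag{4.3}$$

Call a finite set $S\subset\mathbb Z^d$ *sparse* if $\sum_{y'\in S\setminus\{y\}}R/|y-y'|\le1$ for all $y\in S$.

**Lemma 4.2.** If $L$ is large and $S$ is sparse, the probability that all sites of $S$ lie in cells noisy for $\eta$ is at most $p_L^{|S|}$.

*Proof.* The corresponding windows are disjoint. By sparseness, the covariance matrix of $\eta$ on their union has row sums at most $CL^2$. Therefore $Z=(\sum_x\operatorname{dev}_x(\eta)^2)^{1/2}$, summed over these cells, is a $CL^{(2-d)/2}$-Lipschitz function of a standard Gaussian vector.

The Gaussian Poincaré inequality and $E\langle\eta^2\rangle_x=g(0,0)/2$ give $E\operatorname{dev}_x^2\le CL^{2-d}$. Gaussian concentration now gives $P(Z\ge\delta|S|^{1/2})\le\exp(-c\delta^2L^{d-2}|S|)$. ∎

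## 5. Equilibrium measures of connected sets

Let $K$ be finite and connected, let $x\in K$, and let $2\le s\le\frac12\operatorname{diam}K$ be an integer. Then $K$ contains sites $y_1,\dots,y_s$ with $|y_i-x|=i$. Since $\sum_jg(y_i,y_j)\le C\log s$,
$$\operatorname{cap}(K\cap B(x,s))\ge\frac{cs}{\log s};\qquad\text{in particular}\quad\operatorname{cap}K\ge c\sqrt{\operatorname{diam}K}.\tag{5.1}$$
By the last-exit decomposition in $B(x,4s)$,
$$P_z(\text{hit }K\text{ before leaving }B(x,4s))\ge cs^{3-d}/\log s\qquad(z\in B(x,2s)).\tag{5.2}$$

Put $m_n=\sup\{e_K(x):K\text{ finite and connected},\ \operatorname{cap}K\ge n,\ x\in K\}$. Clearly $m_n\le1$.

**Lemma 5.1.** (a) If $K$ is finite and connected and $1\le k\le\operatorname{diam}K$, then $e_K(x)\le Ck^{-1/2}e_K(B(x,k))$.

(b) In $d=3$, $m_n\to0$.

*Proof.* (a) We may assume $x\in K$ and $s=\lfloor k/4\rfloor\ge2$. Under the interlacement intensity measure $\nu$, the point of first entrance into $K$ has distribution $e_K$.

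Let $\tau_1,\tau_2,\dots$ be the successive entrance times into $B(x,2s)$, separated by exits from $B(x,4s)$. Put
$$Z=\sum_j\nu(\tau_j<\infty,\ K\text{ is not visited before }\tau_j).$$
The Markov property at $\tau_j$ gives $e_K(x)\le Cs^{2-d}Z$. The events "the first entrance into $K$ occurs between $\tau_j$ and the next exit" are disjoint. So (5.2) gives $e_K(B(x,4s))\ge cs^{3-d}Z/\log s$. This proves (a).

(b) Apply (5.2) when the walk from $x$ first reaches distance $2s$, for $s=4^j\le\frac12\operatorname{diam}K$. This gives $e_K(x)\le\prod_j(1-c/j)$, which tends to $0$ as $\operatorname{diam}K\to\infty$. ∎

Call $\Omega\subset\mathbb Z^d$ *thin* if $e_K(\Omega)\le R^{-3d}\operatorname{cap}K$ for every finite connected $K\ni0$. The proof of the next lemma uses a tree-counting argument in the style of Ráth [R].

**Lemma 5.2.** Let $R$ be large. Suppose a random set $\Omega$ satisfies $P(S\subset\Omega)\le p^{|S|}$ for all sparse $S$, where $p\le R^{-112d^2}$. Then $\Omega$ is thin with probability at least $1/2$.

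*Proof.* Put $q=16d$, $M=2q$, and $r_j=R^{q^{j+1}}$ for $j\ge-1$. Define
$$\Omega_0=\Omega,\qquad\Omega_{j+1}=\{x\in\Omega_j:\ |\Omega_j\cap B(x,2r_j)|>r_j^{1/4}\}.$$

Since $r_i^{1/4}=r_{i-1}^{4d}$, each $x\in\Omega_{i+1}$ has $M$ "children" in $\Omega_i\cap B(x,2r_i)$ at mutual distances greater than $r_{i-1}^3$. They can be chosen greedily. Thus a point of $\Omega_j$ is the root of a tree with $M^j$ leaves in $\Omega$. We number the levels from $0$ at the leaves.

The leaves below a vertex of level $i$ lie within distance $4r_{i-1}$ of it. So two leaves whose last common ancestor has level $i+1$ are at distance at least $r_{i-1}^3/2$. The set of leaves is sparse, because
$$\sum_{i\ge0}2RM^{i+1}r_{i-1}^{-3}\le1 .$$

The number of such trees rooted in $B(0,r_j)$ is at most
$$r_j^{2d}\prod_{i<j}r_i^{2dM^{j-i}}\le R^{6dqM^j}.$$
As $p\le R^{-7dq}$, with probability at least $1-\sum_jR^{-dqM^j}\ge1/2$ we have $\Omega_j\cap B(0,r_j)=\emptyset$ for all $j\ge0$.

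Work on this event. Let $K\ni0$ be finite and connected, and let $j\ge0$ be minimal with $\operatorname{diam}K\le r_j$. Then $K\cap\Omega_j=\emptyset$. For $i<j$, every ball of radius $r_i$ contains at most $r_i^{1/4}$ points of $\Omega_i\setminus\Omega_{i+1}$. By Lemma 5.1(a),
$$e_K(\Omega_i\setminus\Omega_{i+1})\le Cr_i^{-1/2}\sum_ye_K(y)\,\big|(\Omega_i\setminus\Omega_{i+1})\cap B(y,r_i)\big|\le Cr_i^{-1/4}\operatorname{cap}K .$$
Summing over $i$ gives $e_K(\Omega)\le CR^{-4d}\operatorname{cap}K$. ∎

## 6. The capacity upper bound and analyticity

*Proof of the upper bounds in Theorem 3.* Take $\varepsilon<\min(a_0,1)/4$, and fix $L=L(\varepsilon)$ so large that the preceding lemmas apply with $p=p_L$ and that $3R^{-2d}\le\varepsilon/2$. We may assume $n$ is so large that $\operatorname{cap}\mathcal C\ge n$ implies $\operatorname{diam}\mathcal C\ge2r$.

We use Talagrand's convex distance inequality [T] in the following form. Suppose $\xi$ has independent coordinates and $P(\xi\in\mathcal B)\ge1/2$. Then, with probability at least $1-2e^{-t}$, for every non-negative weight vector $\alpha$ there is $\xi'\in\mathcal B$ with
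$$\sum_i\alpha_i\mathbf 1\{\xi_i\ne\xi_i'\}\le2\sqrt t\,\|\alpha\|_2 .$$

Apply this to the Bernoulli marks of one class, with $\mathcal B$ the event that the union of the marked cells is thin. Lemma 5.2 gives $P(\mathcal B)\ge1/2$. Use the weights $\alpha_x=e_K(Q_x)$. They satisfy $\|\alpha\|_2^2\le L^dm_n\operatorname{cap}K$ when $\operatorname{cap}K\ge n$. (To stay in a finite product space, first restrict to $K$ inside a large box, then let the box grow.)

Now use (3.3) and sum over classes. Outside an event of probability $2R^de^{-t}$, every finite connected $K\ni0$ with $\operatorname{cap}K\ge n$ satisfies
$$e_K(\text{irregular cells})\le\big(R^{-2d}+C(L)\sqrt{tm_n/n}\big)\operatorname{cap}K .\tag{6.1}$$

Suppose that $\mathbb P^u(n\le\operatorname{cap}\mathcal C<\infty)>(2R^d+2)e^{-t}$. Let $\mathcal A$ be the set of fields whose noisy cells form a thin set. It has probability at least $1/2$ by Lemmas 4.2 and 5.2. Lemma 4.1 provides a configuration satisfying $n\le\operatorname{cap}\mathcal C<\infty$, (6.1) and (4.1).

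Let $K$ be the union of the cells meeting $\mathcal C$. It is connected, contains $0$, and has capacity at least $n$. The measure $e_K$ is supported on boundary cells. By (6.1), thinness and (4.3), the irregular, noisy and rough cells together carry a fraction of $e_K$ that is at most
$$3R^{-2d}+C(L)\big(\sqrt{tm_n/n}+tm_n/n\big).$$
This is at most $\varepsilon$ if $t\le c_1n/m_n$, for some $c_1=c_1(\varepsilon)>0$.

On the rest of the support, (3.4) and (4.2) give $||\sqrt u+f|-s_*|\le2\varepsilon$, and hence $|f|\ge a-2\varepsilon$. By (2.1),
$$t\ge\mathcal E(f)\ge(1-\varepsilon)^2(a-2\varepsilon)^2n .$$
We conclude that
$$\mathbb P^u(n\le\operatorname{cap}\mathcal C<\infty)\le(2R^d+2)\exp\big(-n\min\{c_1/m_n,\ (1-\varepsilon)^2(a-2\varepsilon)^2\}\big).$$
Since $m_n\le1$, this gives the uniform exponential bound. In $d=3$, use Lemma 5.1(b) and let $\varepsilon\to0$. ∎

*Proof of Theorem 4.* As in [PS], we group clusters by capacity. Let $S\ni0$ be finite and connected, and let $\bar S$ be $S$ together with its neighbours. From any site of $\bar S$ the walk hits $S$ with probability at least $1/(2d)$. Thus $\operatorname{cap}\bar S\le2d\operatorname{cap}S$.

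Conditioning on the number of trajectories that meet $\bar S$ gives
$$p_S(u):=\mathbb P^u(\mathcal C=S)=e^{-u\operatorname{cap}\bar S}\sum_kb_ku^k,\qquad0\le b_k\le(\operatorname{cap}\bar S)^k/k! .$$
So $p_S$ is entire, and
$$|p_S(z)|\le e^{2d(|z|-\operatorname{Re}z)\operatorname{cap}S}\,p_S(|z|).$$

By (5.1), only finitely many $S$ have $\operatorname{cap}S<n+1$, and they satisfy $|S|\le C(n+1)^{2d}$. Fix $u_0>0$ with $u_0\ne u_*$. The uniform bound in Theorem 3 gives, for $z$ in a small complex disc about $u_0$,
$$\sum_{S:\ n\le\operatorname{cap}S<n+1}|S|^j|p_S(z)|\le Ce^{-cn/2}.$$
Hence $\sum_S|S|^jp_S$ is holomorphic on that disc for each $j\ge0$. Finally, $\theta(u)=e^{-u/g(0,0)}-\sum_Sp_S(u)$. ∎

## 7. The volume upper bound and the shape

We first record the usual proof of the Pólya–Szegő inequality, allowing cracks. Write $F^*$ for the symmetric decreasing rearrangement of $F$.

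**Lemma 7.1.** Let $\Sigma\subset\mathbb R^d$ be closed, with $(d-1)$-dimensional measure at most $\sigma$. Let $F\ge0$ be bounded, tend to $0$ at infinity, and be locally Lipschitz off $\Sigma$ with bounded gradient. Suppose $I(F)$, computed off $\Sigma$, is finite.

Put $E_t=\{F>t\}$, let $b(t)$ be the perimeter of a ball of volume $|E_t|$, and put $k(t)=(\operatorname{Per}E_t-\sigma)/b(t)$. If $k\ge1/2$ on $(0,\operatorname{ess\,sup}F)$, then $F^*$ is Lipschitz and
$$I(F)\ge\frac1{2d}\int k(F^*)^2|\nabla F^*|^2 .$$

*Proof.* Put $v(t)=|E_t|$. Since $\partial E_t\subset\{F=t\}\cup\Sigma$, the coarea formula gives
$$\int_s^tk(\tau)b(\tau)\,d\tau\le\int_{E_s\setminus E_t}|\nabla F| .$$
Bounding the right side by $\|\nabla F\|_\infty(v(s)-v(t))$ shows that $F^*$ is Lipschitz. Applying Cauchy–Schwarz instead, and differentiating, gives
$$-\frac d{dt}\int_{E_t}|\nabla F|^2\ge\frac{k(t)^2b(t)^2}{|v'(t)|}\qquad\text{for a.e. }t.$$
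In polar coordinates, the integral of the right side equals $\int k(F^*)^2|\nabla F^*|^2$. ∎

In this section and the next, $N$ is the linear scale of the cluster. Take $N=n^{1/d}$, $A=2/\gamma$ and $L=L_n$. Then $p_L\le e^{-(\log n)^2}$. Both upper bounds in Theorem 1 follow from the next proposition.

**Proposition 7.2.** Let $\mathcal D_n\subset\{n\le|\mathcal C|<\infty\}$ be events for $\ell$. Suppose $\limsup N^{2-d}\log\mathbb P^u(\mathcal D_n)\ge-w$ for some finite $w$. Then $w\ge\Lambda(a)$. If $w=\Lambda(a)$, then along a subsequence there are configurations in $\mathcal D_n$ with $\operatorname{Asym}_L(\mathcal C)\to0$.

*Proof.* *Step 1: choice of configurations.* Fix $\varepsilon$ and put $t=(w+\varepsilon)N^{d-2}$. For infinitely many $n$ we have $\mathbb P^u(\mathcal D_n)\ge5e^{-t}$.

By Section 6 and (5.1), the event $\{N^{2d}<\operatorname{diam}\mathcal C<\infty\}$ has probability at most $Ce^{-cN^d}\le e^{-t}$. By (3.3), the probability that $B(0,2N^{2d})$ contains more than $R^d\lceil t\rceil$ irregular cells is at most $R^d(N^Cp_L)^t\le e^{-t}$.

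Remove these two events from $\mathcal D_n$. Apply Lemma 4.1, with $\mathcal A$ the set of fields that have no noisy cell in $B(0,2N^{2d})$. This set has probability tending to one by Lemma 4.2.

Call a cell *good* if it is regular and satisfies (4.2). By (4.3), we obtain a configuration in $\mathcal D_n$, and $f\in\mathcal H$ with $\mathcal E(f)\le t$, for which all but $N^{d-2+o(1)}\le N^{d-3/2}$ of the cells meeting $\mathcal C$ are good. By a diagonal choice, we may let $\varepsilon\to0$ along a subsequence of $n$. All limits below are along this subsequence.

*Step 2: passage to the continuum.* Interpolate $|\sqrt u+f|$ multilinearly, and rescale space by $1/N$ to obtain a Lipschitz function $\Phi$. By convexity, multilinear interpolation does not increase energy. So $I(\Phi)\le w+o(1)$.

Put $D=N^{-1}D_L(\mathcal C)$, and define $\rho_n$ by $\omega_d\rho_n^d=|D|$. Note that $|D|\ge1$. Let $\Sigma$ be the union of the boundaries of the cubes of $D$ that are not good. These cubes have total volume $o(1)$, and $\Sigma$ has area at most
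$$\sigma:=CN^{d-3/2}(L/N)^{d-1}\longrightarrow0 .$$
Every point of $\partial D$ lies on the cube of a boundary cell. Therefore (3.4) and (4.2) give $|\Phi-s_*|\le2\varepsilon$ on $\partial D\setminus\Sigma$.

It follows that the functions
$$F=\mathbf 1_D+\mathbf 1_{D^c}\min\Big\{1,\frac{|\Phi-\sqrt u|}{a-2\varepsilon}\Big\},\qquad\Psi=\mathbf 1_D\,(s_*-2\varepsilon-\Phi)_+$$
are locally Lipschitz off $\Sigma$. Their gradients live on $D^c$ and $D$ respectively, so
$$(a-2\varepsilon)^2I(F)+I(\Psi)\le w+o(1).\tag{7.1}$$
All sites of $\mathcal C$ are large, and $h_x\le\Psi+3\varepsilon$ on a good cube. So (R1) gives
$$1\le\int_D\vartheta(\Psi+4\varepsilon)+\varepsilon|D|+o(1).\tag{7.2}$$

*Step 3: rearrangement.* For $t<1$, the level set $\{F>t\}$ contains $D$. By the isoperimetric inequality, Lemma 7.1 applies to $F$ with $k\ge1-C\sigma$. Since $F^*=1$ on $\mathbb B_{\rho_n}$,
$$I(F)\ge(1-o(1))I(F^*)\ge(1-o(1))\kappa\rho_n^{d-2}.\tag{7.3}$$
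As $a>0$, the radii $\rho_n$ are bounded.

Replace $\Psi$ by $\min(\Psi,t_0)$, where $t_0=\sup\{t>0:|\{\Psi>t\}|\ge\sqrt\sigma\}$ and $\sup\emptyset=0$. This changes $\Psi$ on a set of volume at most $\sqrt\sigma$, so (7.1) and (7.2) persist. Lemma 7.1 now applies to $\Psi$ with $k\ge1-C\sqrt\sigma$. It gives $I(\Psi^*)\le(1+o(1))I(\Psi)$, and $\Psi^*$ is supported in $\overline{\mathbb B}_{\rho_n}$.

Pass to a further subsequence along which $\rho_n\to\rho$, and $\Psi^*\to\psi$ weakly in $H^1$ and almost everywhere. Then $0\le\psi\in H^1_0(\mathbb B_\rho)$. Equimeasurability, (7.2), upper semicontinuity of $\vartheta$ and Fatou's lemma give $\int_{\mathbb B_\rho}\vartheta(\psi)\ge1$. Hence
$$\Lambda(a)\le a^2\kappa\rho^{d-2}+I(\psi)\le w .\tag{7.4}$$

*Step 4: the case of equality.* Suppose $w=\Lambda(a)$. Then (7.1), (7.3) and (7.4) force $I(F)\to\kappa\rho^{d-2}$. Fix $\tau\in(0,1)$ and let $E_t=\{F>t\}$.

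The function $\min(F^*,\tau)/\tau$ equals $1$ on a ball of volume $|E_\tau|$. Comparing its energy with $I(F^*)$ gives
$$|E_\tau|\le\tau^{-2d/(d-2)}|D|+o(1).\tag{7.5}$$

Similarly, $I((F^*-\tau)_+)\ge(1-\tau)^2\kappa\rho_n^{d-2}$. With $k_\tau=\inf_{\tau<t<1}k(t)$, Lemma 7.1 therefore gives
$$I(F)\ge\kappa\rho_n^{d-2}\big(1-o(1)+(k_\tau^2-1)_+(1-\tau)^2\big).$$
So $k_\tau\to1$, and there are levels $t_n\in(\tau,1)$ with $\operatorname{Per}(E_{t_n})/b(t_n)\to1$.

The quantitative isoperimetric inequality [FMP] states that
$$\min_B\frac{|E\triangle B|}{|E|}\le C\Big(\frac{\operatorname{Per}E}{\operatorname{Per}B}-1\Big)^{1/2},$$
where $B$ ranges over balls of volume $|E|$. Thus $E_{t_n}$ differs from a ball by volume $o(1)$. Since $D\subset E_{t_n}\subset E_\tau$, (7.5) gives $\limsup\operatorname{Asym}_L(\mathcal C)\le C(\tau^{-2d/(d-2)}-1)$. Let $\tau\uparrow1$. ∎

## 8. Lower bounds

We use the tilted interlacements of Li and Sznitman [LS]. The properties we need follow directly from (Q3) and Lemma 3.1.

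### A smooth profile

Given $\alpha>0$, there are radii $\rho<\rho'$ and a smooth function $\Phi>0$, equal to $\sqrt u$ outside a compact set, such that
$$\Phi<s_*\ \text{ on }\overline{\mathbb B}_\rho,\qquad\Phi>s_*\ \text{ on }\partial\mathbb B_{\rho'},\tag{8.1}$$
$$\int_{\mathbb B_\rho}\vartheta(s_*-\Phi)>1,\qquad I(\Phi)\le\Lambda(a)+\alpha .\tag{8.2}$$

To construct it, take $(\rho,\psi)$ nearly optimal in (1.1), and a small $b>0$. Define $\Phi$ in three pieces:

* on $\mathbb B_\rho$, put $\Phi=\max(s_*-b-\psi,\,b)$;
* between the radii $\rho$ and $\rho'=\rho+b$, let $\Phi$ rise linearly from $s_*-b$ to $s_*+b$;
* outside $\mathbb B_{\rho'}$, let $\Phi$ be harmonic with limit $\sqrt u$.

The middle shell has energy $O(b)$. So as $b\to0$, the energy is at most $a^2\kappa\rho^{d-2}+I(\psi)+o(1)$, and the integral in (8.2) is at least $1-o(1)$. Now cut off $\Phi-\sqrt u$ far away, mollify, and dilate slightly. Continuity of $\vartheta$ on $(0,\infty)$ gives (8.2).

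### The tilted measure

Put $\varphi(y)=\Phi(y/N)$ and $V=-\Delta\varphi/\varphi$, where $\Delta$ is the generator of the walk. Then $V$ has finite support and $|V|\le CN^{-2}$. Constants in this section may depend on $\Phi$.

Let $V'$ be finitely supported, with $\langle V',f^2\rangle<\mathcal E(f)$ for all non-zero $f\in\mathcal H$. By (Q3), $\mathbb E^ue^{\langle V',\ell\rangle}$ is a ratio of two finite Gaussian integrals. Completing the square gives
$$\log\mathbb E^ue^{\langle V',\ell\rangle}=\sup_{f\in\mathcal H}\big\{\langle V',(\sqrt u+f)^2\rangle-\mathcal E(f)\big\}.$$
Summation by parts gives, for every function $k$ of finite energy,
$$\mathcal E(\varphi k)-\langle V,\varphi^2k^2\rangle=\mathcal E_\varphi(k):=\frac1{2d}\sum_{\{y,y'\}}\varphi(y)\varphi(y')(k(y)-k(y'))^2\ge c\,\mathcal E(k).$$

For a box $B$ of side $l$ and $k\in\mathcal H$, we have $\operatorname{avg}_Bk^2\le Cl^{2-d}\mathcal E(k)$, because the Green matrix on $B$ has norm at most $Cl^2$. Take $V'=V+z\mathbf 1_B/|B|$ with $|z|\le cl^{d-2}$, and substitute $\sqrt u+f=\varphi(1+k)$. We obtain
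$$\begin{aligned}\log\mathbb E^ue^{\langle V,\ell\rangle+z\operatorname{avg}_B\ell}&=\sup_{k\in\mathcal H}\big\{z\operatorname{avg}_B\varphi^2(1+k)^2-\mathcal E_\varphi(k)\big\}\\&=z\operatorname{avg}_B\varphi^2+O(z^2l^{2-d}).\end{aligned}\tag{8.3}$$

In particular, $\tilde{\mathbb P}=e^{\langle V,\ell\rangle}\mathbb P^u$ is a probability measure and $\tilde{\mathbb E}\ell_y=\varphi(y)^2$. Its relative entropy is
$$H(\tilde{\mathbb P}\,|\,\mathbb P^u)=\langle V,\varphi^2\rangle=\mathcal E(\varphi)=(I(\Phi)+o(1))N^{d-2}.\tag{8.4}$$

### The cluster under the tilted measure

Take $L=\lceil(\log N)^{2/\gamma}\rceil$ and a small $\varepsilon$. Fix a cell $Q_x$ and put $Y=\sum_{y\in B(x,R)}V(y)\ell_y$. Since $R^dN^{-2}\to0$, (8.3) gives $\tilde{\mathbb E}e^{|Y|}\le2$.

The density $e^{\langle V,\ell\rangle-Y}$ depends only on $\ell$ outside $B(x,R)$. By Cauchy–Schwarz and Lemma 3.1,
$$\tilde{\mathbb P}(Q_x\text{ irregular})^2\le\tilde{\mathbb E}\big[e^{-Y};Q_x\text{ irregular}\big]\ \tilde{\mathbb E}e^Y\le4p_L .$$
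Also, (8.3) and Chernoff's bound give $|\sqrt{\lambda_x}-\Phi(x/N)|\le\varepsilon$ outside an event of probability $2e^{-c(\varepsilon)L^{d-2}}$.

So, with $\tilde{\mathbb P}$-probability tending to one, every cell in $B(0,2\rho'N)$ is regular and satisfies $|\sqrt{\lambda_x}-\Phi(x/N)|\le\varepsilon$. On this event, for $\varepsilon$ small and $N$ large:

* By (8.1) and (R3), each cell with $x\in N\mathbb B_\rho$ contains large sites, and all of them belong to one cluster $C$.
* By (8.1) and (R2), $C$ cannot cross $N\partial\mathbb B_{\rho'}$. So $C$ is finite.
* By (R1) and (8.2), $|C|\ge N^d$.

Now use (8.4) in the entropy inequality
$$\mathbb P^u(E)\ge\tilde{\mathbb P}(E)\exp\Big\{-\frac{H(\tilde{\mathbb P}\,|\,\mathbb P^u)+e^{-1}}{\tilde{\mathbb P}(E)}\Big\}.$$
Such a cluster exists in $B(0,2\rho'N)$ with $\mathbb P^u$-probability at least $\exp\{-(I(\Phi)+o(1))N^{d-2}\}$. By translation invariance, requiring it to contain the origin costs at most a factor $CN^d$. Taking $N=n^{1/d}$ and letting $\alpha\to0$ completes the proof of Theorem 1.

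For Theorem 3, build $\Phi$ in the same way from $\rho=1$ and $\psi=0$. Then (8.1) holds and $I(\Phi)\le a^2\kappa+\alpha$. The resulting finite cluster meets every cell with $x\in N\mathbb B_1$.

Choose one site of the cluster in each such cell, and weight these sites by a continuous probability density on $\mathbb B_1$. Pairs of equal or adjacent cells contribute $O((L/N)^d)=o(N^{2-d})$ to the Green energy. Since $g(y,y')\sim\kappa^{-1}\|y-y'\|_2^{2-d}$, the other pairs give a convergent Riemann sum. Optimising the density gives $\operatorname{cap}C\ge(\kappa-o(1))N^{d-2}$.

Take $\kappa N^{d-2}=(1+\alpha)n$ and let $\alpha\to0$. This completes the proof of Theorem 3. ∎

## 9. The torus

Now $N$ is the side of the torus and $t=uN^d$. Let $P_N$ be the law of the walk $X$ started from the uniform distribution. Our events are rare and not monotone, so we need a comparison with small *relative* error.

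**Lemma 9.1.** Fix $A'>0$ and $\beta\in(0,1)$. Let $K$ be one box, or the union of two boxes at distance at least $N^\beta$, with sides at most $(\log N)^{A'}$. Let $\mathbb P^K$ describe independent interlacements of level $u$, one for each box. Uniformly in $K$, and in events $E$ determined by the vacant set in $K$,
$$P_N(E;\ X_0,X_t\notin K)=(1+o(1))\,\mathbb P^K(E)+O(N^{-3d}),\tag{9.1}$$
$$P_N(E\mid X_0=z)\le(\log N)^C\big(\mathbb P^K(E)+N^{-d}\big)\qquad(z\notin K).\tag{9.2}$$

*Proof.* Write $\approx$ for equality up to a factor $1+O(N^{-c})$. Let $\mathsf e$ be the sum of the $\mathbb Z^d$ equilibrium measures of the boxes, and $|\mathsf e|$ its mass. On the inner boundary of $K$ we have $\mathsf e\ge c/|K|$. Let $U$ be the $N^\beta/10$-neighbourhood of $K$, and put $T=N^{5/2}$.

We use two standard estimates. The walk stays in $U$ for time $T$ with probability $O(e^{-c\sqrt N})$. Also, writing $H_K$ for the hitting time,
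$$P_z(H_K\le s)\le C|K|\big(N^{-\beta(d-2)}+sN^{-d}\big)\qquad(z\notin U).\tag{9.3}$$

*Step 1: the killed walk.* Let $\lambda$ be the principal eigenvalue of $-\Delta$ with killing on $K$. Let $\chi\ge0$ be its eigenfunction, with mean square one on the torus.

The test function $\mathbf 1_{K^c}$ gives $\lambda\le C|K|N^{-d}$. By min–max, all other eigenvalues are at least the spectral gap of the torus, which is at least $cN^{-2}$. The Poincaré inequality shows that $\chi-1$ has mean square $O(N^{-c})$.

The law of $X_T$ is at most twice the uniform law. Hence
$$\chi(z)=e^{\lambda T}E_z[\chi(X_T);H_K>T]=P_z(H_K>T)+O(N^{-c}).$$
Until it leaves $U$, the walk behaves as in $\mathbb Z^d$. With (9.3), this gives $\frac1{2d}\sum_{z\sim y}\chi(z)\approx\mathsf e(y)$ for $y$ on the boundary of $K$. Summing the eigenvalue equation gives $\lambda N^d\approx|\mathsf e|$. For $s\ge T$, the killed heat kernel is
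$$p^K_s(z,z')=N^{-d}e^{-\lambda s}\chi(z)\chi(z')+O(e^{-c\sqrt N}).\tag{9.4}$$
The error is negligible for $s\le t$, because $\lambda t$ is at most polylogarithmic.

*Step 2: cores and gaps.* Assume $X_0,X_t\notin K$. A *gap* is a maximal time interval spent outside $K$ that contains time $0$, contains time $t$, or includes a visit to $U^c$. In this proof, the *cores* $\omega_1,\dots,\omega_k$ are the pieces between consecutive gaps. They determine the vacant set in $K$. Let $y_i,y_i'$ be the endpoints of $\omega_i$.

By (9.3), after each exit from $U$ the walk avoids $K$ for time $cN^d/|K|$ with probability at least $1/2$. So, outside an event of probability $O(N^{-3d})$, we have $k\le(\log N)^C$ and every core lasts at most time $T$. Consider only such sequences. We claim that their law is
$$(1+o(1))\ e^{-u|\mathsf e|}\frac{u^k}{k!}\prod_{i=1}^k\mathsf e(y_i)\,w(d\omega_i)\,\mathsf e(y_i').\tag{9.5}$$

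The case $k=0$ follows from (9.4), so let $k\ge1$. Consider the weight of each gap as a function of its duration $s$. Divide it by the values of $\mathsf e$ at the adjacent core endpoints. For the last gap, divide also by $N^d$. Each of the $k+1$ resulting functions has two properties:

* by (9.4), it is $\approx N^{-d}e^{-\lambda s}$ for $T\le s\le t$;
* its integral over $s<T$ is $O(N^{-c})$. This follows from (9.3) for interior gaps, and from $TN^{-d}\le N^{-1/2}$ for the first and last gaps.

The coefficient of the product in (9.5) is $N^d$ times the convolution of these functions, evaluated at $t$ minus the total duration of the cores. The part where all gaps last at least $T$ equals $(1+o(1))e^{-u|\mathsf e|}u^k/k!$.

At least one gap lasts longer than $T$. So the part with exactly $j\ge1$ shorter gaps is at most
$$2\binom{k+1}j(CN^{-c})^je^{-u|\mathsf e|}\frac{u^{k-j}}{(k-j)!}.\tag{9.6}$$
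Relative to the main term this is at most $(Ck^2N^{-c})^j$, whose sum over $j\ge1$ is $o(1)$. This proves (9.5).

*Step 3: comparison.* Under $\mathbb P^K$, order the Poisson$(u|\mathsf e|)$ trajectories by label, and cut them into cores by the same rule. The excluded sequences again have probability $O(N^{-3d})$.

Configurations with one core per trajectory contribute exactly the main term of (9.5). A gap inside a trajectory has weight $O(N^{-c})\mathsf e(y_i')\mathsf e(y_{i+1})$. So configurations with $j$ such gaps contribute at most (9.6). Hence (9.5) also holds under $\mathbb P^K$, which proves (9.1).

For a walk started at $z\notin K$, only the first gap changes. Its normalised weight is at most $2N^{-d}e^{-\lambda s}$ for $s\ge T$, and has integral at most $C|K|$ over $s<T$. This costs a polylogarithmic factor. Since $P_z(X_t\in K)\le2|K|N^{-d}$, (9.2) follows. ∎

*Proof of Theorem 2.* Choose even integers $r\sim(\log N)^{1/d}$ and $m\sim(\log N)^{A'}$, with $A'$ large. If $u>u_*$, let $G_s(x)$ now denote the event that $x$ is not joined to distance $s$.

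By Lemma 9.1, (Q1), (Q2) and reversibility, the following hold with probability tending to one:

* $|X_0-X_t|\ge\sqrt N$;
* $G_m(x)$ holds at every $x$ farther than $2m$ from both $X_0$ and $X_t$;
* $G_r(x)$ holds at every $x$ whose distance from $X_0$ or $X_t$ lies in $(2r,100m]$.

Call a component *small* if its diameter is at most $4m$. Any other component contains a site as in the second item that is joined to distance $m$. So for $u>u_*$ all components are small. For $u<u_*$, (G) shows that exactly one component is not small. It has diameter at least $N/3$, so it is the largest. In both cases $M_N$ is the largest volume of a small component.

A small component within distance $50m$ of an endpoint of the walk has diameter at most $4r$. Otherwise it would contain a site as in the third item that is joined to distance $r$. This is impossible for $u>u_*$, and for $u<u_*$ it contradicts smallness by (G). These components have volume $O(\log N)$ and can be ignored.

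Put $n=(b\log N)^{d/(d-2)}$, where $0<b\Lambda(a)<2d$. Let $E_y$ be the event that the component of $y$ is small and has volume at least $n$. It is determined in $B(y,5m)$. By Theorem 3 and (5.1), $\mathbb P^u(4m<\operatorname{diam}\mathcal C<\infty)\le N^{-3d}$. So Theorem 1 gives
$$\mathbb P^u(E_y)=N^{-b\Lambda(a)+o(1)}.$$

If $b\Lambda(a)>d$, then (9.1) and a union bound give $P_N(M_N\ge n)\to0$.

If $b\Lambda(a)<d$, choose $\beta>0$ with $d(1-\beta)>b\Lambda(a)$. Take $cN^{d(1-\beta)}$ sites at mutual distances at least $2N^\beta$. Let $Z$ count those sites $y$ for which $E_y$ occurs and $X_0,X_t\notin B(y,5m)$. Applying (9.1) to one box and to two boxes gives $E_NZ\to\infty$ and $E_NZ^2=(1+o(1))(E_NZ)^2$. So $P_N(M_N\ge n)\to1$. This proves the limit for $M_N$.

For the shape, fix $\alpha>0$. The sequence $L_n$ in Theorem 1 is arbitrary, so the strict inequality there holds with a rate $\Lambda'>\Lambda(a)$ that is uniform over $(\log n)^A\le L\le(\log n)^{A+2}$. Choose $b$ with $b\Lambda(a)<d<b\Lambda'$. With high probability $M_N\ge n$. By (9.1) and a union bound, with high probability no small component of volume at least $n$ has asymmetry greater than $\alpha$.

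Finally, apply (9.1) with one and two boxes to the events "the component of $y$ has diameter greater than $4m$". Their empirical density has mean $\theta(u)+o(1)$ and variance $o(1)$. This gives the density of the giant component. ∎
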